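\documentclass[11pt]{amsart}

\usepackage[centertags]{amsmath}
\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\tr}{\mathsf{T}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title[The pivot algorithm]{Quasi-polynomial mixing of the planar pivot algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A self-avoiding walk on the square lattice is a nearest-neighbor path that
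visits no point twice. The pivot algorithm is a Markov chain on the set of
such walks with $n$ vertices. It chooses a vertex and a lattice symmetry at
random, applies the symmetry to the part of the walk beyond the vertex, and
keeps the result if it is self-avoiding. Simulations suggest that the chain
relaxes in polynomial time, but it has been an open problem to rule out
even exponentially narrow bottlenecks. We prove that the spectral gap is at
least $\exp(-C(\log n)^5)$, so that the chain mixes in quasi-polynomial
time from every initial walk. No hypothesis on critical exponents is
needed. The proof routes a flow through the state space by cutting a walk
into pieces and resampling the shorter ones recursively. A planar matching
argument lets us move the other pieces out of the way while losing very
little information about them.
\end{abstract}
\maketitle

\section{Introduction}
\label{S:intro}

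A {\em self-avoiding walk} with $n$ vertices is a sequence
$w=(w_1,\ldots,w_n)$ of distinct points of $\Z^2$ in which consecutive
points are neighbors. We identify walks that differ by a translation and
write $\CW_n$ for the resulting finite set. A member of $\CW_n$ can be
recorded as a word of length $n-1$ in the compass directions
$\mathrm{N},\mathrm{E},\mathrm{S},\mathrm{W}$.

The {\em pivot algorithm} is the following Markov chain on $\CW_n$. Pick $k$
uniformly from $\{1,\ldots,n-1\}$ and pick uniformly one of the eight
symmetries of $\Z^2$ that fix $w_k$. Apply the symmetry to
$w_{k+1},\ldots,w_n$. Move to the resulting path if it is self-avoiding, and
stay at $w$ if it is not. For example, take $w=\mathrm{EENNW}$ and $k=3$. A
clockwise quarter turn produces $\mathrm{EEEEN}$, which is accepted. A
counterclockwise quarter turn produces $\mathrm{EEWWS}$, which is rejected.
The transition matrix is symmetric, and so the uniform distribution is
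reversible.

The chain was introduced by Lal \cite{Lal}. Madras and Sokal \cite{MSo}
proved that it is irreducible and showed by heuristic arguments and
experiments that it is remarkably efficient. With the implementations of
Kennedy \cite{Ken} and Clisby \cite{Cli} it has become the standard tool for
simulating long walks. Its relaxation time is expected to grow like a small
power of $n$, provided that no slow modes have been overlooked
\cite[Section 2.2]{LMS}. However, as Sokal \cite{Sok} points out, a high
acceptance rate does not exclude bottlenecks in the state space. The
analysis of the rate of convergence is posed as an open problem in
\cite[Appendix B]{LP}, and we know of no published subexponential upper
bound on the mixing time. Randall and Sinclair \cite{RS} obtain a polynomial
bound for a different chain, in which the length of the walk varies, under
an unproved hypothesis on the numbers of walks.

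We show here that the relaxation time and the worst-case mixing time of the
pivot algorithm on $\Z^2$ are at most
\[
\exp\bigl(C(\log n)^5\bigr)
\]
for an absolute constant $C$. The formal statement is Theorem~\ref{T:main}.

Following the method of multicommodity flows \cite{SJ,Sin}, we join two
independent uniform walks by a random sequence of pivots that is not too
likely to pass through any particular walk. The proof of irreducibility in
\cite{MSo} is of no use for this, because it sends every walk to a straight
rod. We have to replace the old walk by a new one a piece at a time, keeping
almost all of the entropy throughout.

There are two obstacles. The first is that a pivot inside a piece swings one
side of the walk against the other. We can work freely on a piece if the two
sides are confined to opposite quadrants, and the unfolding of Hammersley
and Welsh \cite{HW} will put them there. But that unfolding can use of order
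$\sqrt n$ reflections, and the position of each one is forgotten. In
Section~\ref{S:unfold} we use planarity and an augmenting path argument to
choose the mirrors so that each reflection is {\em injective} once its scale
is known.

The second obstacle is that we cannot cut a walk where we like. A cut has to
be made at an extreme point, and it may detach only a few vertices. If the
remainder were unfolded again after each cut, the losses would accumulate.
We therefore always return to a sub-walk of the {\em original} walk before
making the next cut (Section~\ref{S:frames}). We resample the short pieces
at once and continue with the long one, as in the heavy path decomposition
of a tree \cite{ST}. This reduces the problem for $n$ vertices to the
problem for $\lceil n/2\rceil$ vertices (Section~\ref{S:resample}), a
halving that recalls the dimerization method of \cite{Ale}.

The resampled pieces run between opposite corners of a rectangle that
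contains them, and we need to know that such walks are not too rare. The
estimates in \cite{HW,Hut,DGHM,Lu} are too weak for this purpose. The
strongest, due to Lu \cite{Lu}, determines $\#\CW_n$ up to a factor
$\exp(o(n^{1/3}))$. We prove the auxiliary estimate that we need in
Section~\ref{S:count}. The plan of that section is the one in \cite{Lu}:
bridges of comparable span are grouped together, a planar constraint at
each fold offsets a renewal factor, and the ordering of the spans
contributes a factorial. Our bound for a single fold comes from the
injection of Section~\ref{S:unfold}.

We do not obtain the polynomial bound that is believed to hold. Each of the
$O(\log n)$ levels of our recursion costs a factor $\exp(O((\log n)^4))$.
The argument is also specific to two dimensions.

\section{Walks, bridges and corner walks}
\label{S:walks}

From now on {\em walk} means self-avoiding walk. The {\em size} $|w|$ of a
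walk is its number of {\em vertices}, and $\spn(w)$ is the number of rows
that it visits. The height $\hgt(z)$ of a point is its second coordinate.
The words lowest, highest, leftmost and rightmost allow ties. We write
$w[i,j]=(w_i,\ldots,w_j)$, and $C$ denotes an absolute constant that may
change from line to line.

\begin{definition}
A walk is
\begin{itemize}
\item a {\em half-plane walk} if its first vertex is lowest;
\item a {\em bridge} if its first vertex is lowest and its last is highest;
\item a {\em corner walk} if its first vertex is leftmost and its last is
highest;
\item {\em diagonal} if its first vertex is lowest and leftmost and its last
is highest and rightmost.
\end{itemize}
Write $\CB_m$ and $\CD_m$ for the sets of bridges and diagonal walks of size
$m$. Each of $\CW_0$, $\CB_0$, $\CD_0$ consists of an empty walk.
\end{definition}

\begin{definition}
Write $u\oplus v$ for the path that consists of $u$, one step north, and
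$v$. If one of $u,v$ is empty, then $u\oplus v$ is the other. The {\em
transpose} $w^\tr$ is the image of $w$ under $(x,y)\mapsto(y,x)$. The walk
$w^\dagger$ is obtained by reversing the order of the vertices and rotating
by a half turn, and $w^*:=(w^\dagger)^\tr$. Two walks are {\em congruent} if
they differ by a lattice symmetry and possibly a reversal.
\end{definition}

Bridges and diagonal walks are both closed under $\oplus$. The operations
$\tr$, $\dagger$ and $*$ preserve diagonal walks, and $*$ preserves corner
walks.

Let $\mu$ be the connective constant of $\Z^2$. Submultiplicativity gives
\begin{equation}
\label{submult}
\#\CW_m\ge\mu^{m-1};
\end{equation}
see \cite[Section 1.2]{MSl}. The {\em weight} of a walk $w$ is
$\mu^{-|w|}$, the weight of a tuple of walks is the product of their
weights, and the weight of a set is the sum of the weights of its members.

Every nonempty bridge is uniquely a $\oplus$-product of {\em irreducible}
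bridges, those that are not products of two nonempty bridges. Kesten
\cite{Kes} proved that the irreducible bridges have total weight $1$; see
also \cite[Section 4.2]{MSl}. (A bridge of size $m$ becomes an $m$-step
bridge in the usual sense when a north step is put in front of it.) Size and
span are additive under $\oplus$. Hence the weight of the bridges of a given
size, or of a given span, is a renewal probability and is at most $1$. In
particular,
\begin{equation}
\label{supermult}
\#\CD_m\le\#\CB_m\le\mu^m.
\end{equation}
Let $Y_1,Y_2,\ldots$ be the spans of independent irreducible bridges chosen
according to their weights. Let $U(R)\le R+1$ be the weight of the bridges
of span at most $R$, including the empty one. The first index $N$ with
$Y_1+\cdots+Y_N>2R$ has mean $U(2R)$, and
$\sum_{i\le N}(Y_i\wedge R)\le3R$. By Wald's identity,
\begin{equation}
\label{wald}
U(2R)\,\E[Y_1\wedge R]\le3R.
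\end{equation}

Finally, we recall the decomposition of \cite{HW}. The part of a half-plane
walk up to the last visit to its top row is a bridge $B_1$. If anything
remains, the next step goes south and the remainder, turned upside down, is
a half-plane walk of smaller span. Iterating gives bridges $B_1,\ldots,B_T$
with strictly decreasing spans. They determine the walk, and we call them
its {\em Hammersley--Welsh bridges}.

\section{A path transformation that loses little information}
\label{S:unfold}

\begin{definition}
For a nearest-neighbor path $w$ with $m$ vertices and $1\le a\le m$, let
$\rho_aw$ be the path obtained by reflecting $w[1,a]$ in the horizontal line
through $w_a$. Put
\[
\delta(w):=\hgt(w_1)-\min_i\hgt(w_i).
\]
\end{definition}

The map $\rho_a$ exchanges $\mathrm N$ and $\mathrm S$ in the first $a-1$
steps. Thus the maps $\rho_a$ are commuting involutions.

\begin{definition}
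A walk $w$ of size $m$ is {\em open} if it extends to a self-avoiding path
$(w_i)_{i\in\Z}$ such that
\begin{itemize}
\item $\hgt(w_i)\ge\hgt(w_1)$ for $i<1$ and $\hgt(w_i)\ge\hgt(w_m)$ for
$i>m$;
\item each of the two tails, followed away from $w$, eventually goes
straight north, with the backward tail to the left of the forward tail.
\end{itemize}
\end{definition}

Corner walks are open. For the backward tail take one step west and then go
north, and for the forward tail go north.

\begin{lemma}
\label{L:square}
Let $u$ and $v$ be open walks of size $m$, and suppose that
$\rho_tu=\rho_av$ for some $a\le t$. Suppose also that $u_a$ is lowest in
$u[1,a]$ and that $u_t$ is lowest in $u[t,m]$. Then $\rho_au=\rho_tv$ is
self-avoiding.
\end{lemma}

\begin{proof}
Put $P_1=u[1,a]$, $P_2=u[a,t]$ and $P_3=u[t,m]$. Let $\bar P_1$ and
$\bar P_3$ be the reflections of $P_1$ and $P_3$ in the horizontal lines
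through $u_a$ and $u_t$, respectively. Then $\rho_au=\bar P_1P_2P_3$, while
$\bar P_1P_2\bar P_3$ is $v$ turned upside down. Since $u$ and $v$ are
self-avoiding, a self-intersection of $\rho_au$ must be a point
$z\in\bar P_1\cap P_3$ that is not on $P_2$. Such a point satisfies
$\hgt(u_t)\le\hgt(z)\le\hgt(u_a)$. Equality on the right would give
$z\in P_1\cap P_3$, and equality on the left would give
$z\in\bar P_1\cap\bar P_3$. So both inequalities are strict. Therefore $P_2$
crosses the horizontal line $\ell$ at height $\hgt(z)+\frac12$ an odd number
of times, and it does not do so directly above $z$.

We use the following standard parity fact. Let $\Gamma$ be a doubly infinite
lattice path, not necessarily self-avoiding, whose tails are eventually
vertical. For a lattice point $p\notin\Gamma$, count the steps of $\Gamma$
that cross height $\hgt(p)+\frac12$ to the right of $p$. The parity of this
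count is constant as $p$ moves along a lattice path that avoids $\Gamma$.
The same is true of the count to the left.

First let $\Gamma$ consist of the backward tail of $u$, then $P_1P_2$, and
then the ray going south from $u_t$. The path from $z$ along $P_3$ and the
forward tail of $u$ never goes below $u_t$, and so it avoids $\Gamma$. Far
along this path the count to the right is zero. The only part of $\Gamma$
that meets $\ell$ is $P_2$. Hence $P_2$ crosses $\ell$ an even number of
times to the right of $z$.

Next let $\Gamma$ consist of the vertical ray above $u_a$, then
$P_2\bar P_3$, and then the upside-down forward tail of $v$. The path from
$z$ backwards along $\bar P_1$ and the upside-down backward tail of $v$
never goes above $u_a$, and so it avoids $\Gamma$. Far along this path the
count to the left is zero. Again only $P_2$ meets $\ell$. Hence $P_2$ also
crosses $\ell$ an even number of times to the left of $z$, which is a
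contradiction.
\end{proof}

\begin{proposition}
\label{P:injection}
For each open walk $w$ with $\delta(w)>0$ we can choose an index $a=a(w)$
such that $F(w):=\rho_aw$ is self-avoiding and the following hold.
\begin{itemize}
\item[(i)] The vertex $w_a$ is strictly lower than $w_1,\ldots,w_{a-1}$.
\item[(ii)] The first vertex of $F(w)$ is strictly lower than all of the
vertices of $F(w)$ with index at least $a$.
\item[(iii)] For each $j\ge0$, the map $F$ is injective on the open walks
with $2^j\le\delta(w)<2^{j+1}$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix $m$ and $j$, and let $\CS$ be the set of open walks of size $m$ with
$2^j\le\delta(w)<2^{j+1}$. Say that $a$ is {\em admissible} for $w\in\CS$ if
(i) holds, $\hgt(w_1)-\hgt(w_a)\ge2^j$, and $\rho_aw$ is self-avoiding. An
admissible reflection lowers the first vertex by at least
$2^{j+1}>\delta(w)$, which gives (ii). The first time $\tau(w)$ at which $w$
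visits its bottom row is admissible.

We add the members of $\CS$ to the domain of $F$ one at a time, in
non-decreasing order of $\tau$. We keep $F$ injective, and we keep each
$a(w)$ admissible and at most the largest value of $\tau$ seen so far. Let
$u^0$ be the next walk and put $t=\tau(u^0)$. Given $u^i$, set
$x^i=\rho_tu^i$. If $x^i$ is in the current image of $F$, set
$u^{i+1}=F^{-1}(x^i)$, and otherwise stop. The map $u^i\mapsto u^{i+1}$ is
injective and never takes the value $u^0$. So the $u^i$ are distinct, as are
the $x^i$, and we stop at some $x^k$ that is not in the image of $F$.

Take $i<k$ and write $a=a(u^{i+1})\le t$. Because
$\rho_tu^i=\rho_au^{i+1}$, the walks $u^i$ and $u^{i+1}$ have the same steps
before time $a$ and the same steps after time $t$. Consequently $a$
satisfies the first two conditions of admissibility for $u^i$. By induction
$u^i$ has the same steps after time $t$ as $u^0$, and so $u^i_t$ is lowest
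in $u^i[t,m]$. Lemma~\ref{L:square} shows that
\[
\rho_au^i=\rho_tu^{i+1}=x^{i+1}
\]
is self-avoiding. Thus $x^{i+1}$ is a permitted value for $F(u^i)$.

Now give $u^i$ the value $x^{i+1}$ for $i=k-1,k-3,\ldots$, continuing while
$i\ge0$. The first of these assignments uses the free value $x^k$, and each
later one uses the value that has just been vacated. If $k$ is odd, the last
walk treated is $u^0$. If $k$ is even, then $x^0$ is now free and we give it
to $u^0$.
\end{proof}

\begin{definition}
The {\em multiplicity} of a family of finite sequences is the largest total
number of times that any one object occurs in them. Put
\[
A(m):=(m+1)^{2+2\log_2m}.
\]
\end{definition}

\begin{corollary}
\label{C:corner}
Starting from a corner walk $w$ of size $m$, the iterates of $F$ are corner
walks, and after fewer than $m$ iterations they reach a walk $S_1(w)$ whose
first vertex is lowest. As $w$ ranges over the corner walks of size $m$,
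the sequences $w,F(w),\ldots,S_1(w)$ have multiplicity at most $A(m)$.
\end{corollary}

\begin{proof}
The map $F$ does not change first coordinates. By (i), it raises no vertex
and it fixes the last one. So it preserves corner walks. Write $w^i$ for the
iterates and $a_i=a(w^i)$. It follows from (i) and (ii) that $a_{i+1}<a_i$,
and so the iteration stops. By (ii), the bottom row of $w^{i+2}$ is visited
before time $a_{i+1}$. Up to that time $w^{i+2}$ has the same steps as
$w^i$. Therefore $\delta(w^{i+2})\le\delta(w^i)$.

By (iii), $w$ and $i$ are determined by $w^i$ and the list of the numbers
$\lfloor\log_2\delta(w^k)\rfloor$, $0\le k<i$. This list consists of two
interleaved non-increasing sequences with values between $0$ and $\log_2m$.
It is specified by the number of times each value occurs in each sequence,
and so there are at most $A(m)$ such lists.
\end{proof}

\begin{definition}
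For a corner walk $w$, put
\[
S_2(w):=S_1(w^*)^*
\quad\text{and}\quad
\Phi(w):=S_2(S_1(w)).
\]
\end{definition}

The procedure $S_1$ reflects initial segments in horizontal lines until the
first vertex is lowest. The procedure $S_2$ reflects terminal segments in
vertical lines until the last vertex is rightmost. Both pass only through
corner walks, and both have multiplicity at most $A(m)$. Since $S_1$
preserves first coordinates and $S_2$ preserves heights, the walks $\Phi(w)$
and $S_1(S_2(w))=\Phi(w^*)^*$ are diagonal. If $w$ is diagonal, then
$\Phi(w)=w$.

\begin{corollary}
\label{C:halfplane}
Each half-plane walk of size $m$ can be transformed into one whose first
vertex is leftmost, by reflections of initial or terminal segments in
vertical lines that preserve self-avoidance. If the original walk is a
bridge, then the result is diagonal. The sequences of walks involved have
multiplicity at most $3mA(m)^2$.
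\end{corollary}

\begin{proof}
Cut the walk just before its first visit to its leftmost column, into a
possibly empty part $p$ and a part $q$. Reflect $p$ in that column to obtain
$\bar p$, which is joined to $q$ by an east step. The first vertex of
$\bar p$ is lowest and its last is rightmost, so that $\bar p^\tr$ is a
corner walk. Apply the transpose of the procedure $S_1$ to turn $\bar p$
into $S_1(\bar p^\tr)^\tr$. This part stays strictly to the left of $q$
throughout, and at the end its first vertex is leftmost.

If the original walk is a bridge, then $q$ is a corner walk and we go on to
turn it into $S_2(q)$. The first vertex of $q$ stays leftmost in $q$, and so
there is again no collision. No height has changed, and hence the result is
diagonal. For each value of $|p|$, each of the two stages has multiplicity
at most $A(m)^2$.
\end{proof}

\section{Counting diagonal walks}
\label{S:count}

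\begin{definition}
A walk $w$ of size $m$ is a {\em hairpin} if $w$ or its mirror image in a
vertical line is open and, for some lowest vertex $w_t$, the vertex $w_1$ is
highest in $w[1,t]$ and the vertex $w_m$ is highest in $w[t,m]$.
\end{definition}

\begin{lemma}
\label{L:hairpin}
For $R\ge2$, the hairpins of span at most $R$ have weight at most
$C\,U(2R)\log R$.
\end{lemma}

\begin{proof}
By reversing and taking mirror images, at the cost of a factor $4$, we may
restrict to open hairpins with $\hgt(w_1)\le\hgt(w_m)$. Those with
$\delta(w)=0$ are bridges. If $\delta(w)>0$, then $a(w)\le t$ by
Proposition~\ref{P:injection}(i), and so $w_1$ is highest in the segment
that $F$ reflects. Together with Proposition~\ref{P:injection}(ii), this
shows that the first vertex of $F(w)$ is lowest. The last vertex is still
highest. Thus $F(w)$ is a bridge with the same size as $w$ and with span at
most $2R$. Apply Proposition~\ref{P:injection}(iii) for each
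$j\le\log_2R$.
\end{proof}

\begin{lemma}
\label{L:chain}
Let $R\ge8$ and $r\ge1$ be integers. The tuples $(B_1,\ldots,B_r)$ that
occur as consecutive Hammersley--Welsh bridges of some half-plane walk and
have all their spans in $[R,3R/2)$ have weight at most
\[
R^2\,\frac{(C\log R)^r}{\lfloor(r-1)/2\rfloor!}.
\]
\end{lemma}

\begin{proof}
Call a factorization $B=\alpha\oplus\iota\oplus\beta$ into bridges {\em
central} if $\iota$ is irreducible and the possibly empty bridges
$\alpha,\beta$ have span at most $R-2$. Suppose that
$\spn(B)=L\in[R,3R/2)$, and number the rows of $B$ from $1$ to $L$. An
irreducible factor that meets one of the rows $L-R+2,\ldots,R-1$ gives a
central factorization. The number of these rows is between $R/4$ and $R$.
Hence
\begin{equation}
\label{central}
\sum_{\text{central factorizations of }B}
\frac4R\bigl(\spn(\iota)\wedge R\bigr)\ge1.
\end{equation}

Take central factorizations $B_i=\alpha_i\oplus\iota_i\oplus\beta_i$ of the
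bridges in one of our tuples. Suppose that $\beta_i$ and $\alpha_{i+1}$ are
nonempty. Turn the half-plane walk upside down if necessary, so that $B_i$
descends and $B_{i+1}$ ascends, and measure heights from the last vertex of
$B_i$. We claim that the sub-walk formed by $\beta_i$ and $\alpha_{i+1}$ is
a hairpin. It lies at heights between $0$ and $R-2$. Extend it backwards
along $B_i$ and forwards along $B_{i+1}$ until each extension first reaches
height $R-1$, and then continue both straight north. The resulting path is
self-avoiding. Each extension lies above the vertex where it starts, because
we have cut between factors. This proves the claim.

The hairpin determines the pair $(\beta_i,\alpha_{i+1})$, since $\beta_i$
ends at the last visit to the bottom row. Pairs with an empty member have
weight at most $2U(R)$. By Lemma~\ref{L:hairpin}, all the pairs
$(\beta_i,\alpha_{i+1})$ therefore belong to a set $\CP$, depending only on
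$R$, of weight
\[
\eta\le C\,U(2R)\log R.
\]

Insert (\ref{central}) for each $B_i$. Then sum independently over
$\alpha_1$ and $\beta_r$, over the $r-1$ pairs in $\CP$, and over the $r$
irreducible bridges $\iota_i$, retaining only the constraint that the spans
of the $B_i$ decrease strictly. Without this constraint the sum is at most
\[
U(R)^2\kappa^r\eta^{r-1},
\quad\text{where }\kappa:=\frac4R\,\E[Y_1\wedge R]\le4,
\]
and $\kappa\eta\le C\log R$ by (\ref{wald}). Normalize the terms of the
unconstrained sum to give a product probability measure. Under this measure
the spans of the $B_i$ with $i$ even and $2\le i\le r-1$ are independent and
identically distributed, because they involve disjoint sets of coordinates.
They decrease strictly with probability at most
$1/\lfloor(r-1)/2\rfloor!$.
\end{proof}

\begin{proposition}
\label{P:count}
For $n\ge2$ and $0\le m\le n$,
\[
e^{-C(\log n)^4}\mu^m\le\#\CD_m\le\#\CW_m\le e^{C(\log n)^4}\mu^m.
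\]
\end{proposition}

\begin{proof}
We may take $m=n$. Cut a walk $w$ just after the last visit to its top row,
into parts $p$ and $q$. Then $p^\dagger$ is a half-plane walk, and so is $q$
turned upside down unless it is empty. Let $T(w)$ be the total number of
Hammersley--Welsh bridges of these two walks.

Divide the integers from $8$ to $n$ into $O(\log n)$ intervals, each
contained in some $[R,3R/2)$ with $8\le R\le n$. The bridges of a half-plane
walk whose spans lie in one interval are consecutive. By
Lemma~\ref{L:chain}, their total weight with an extra factor $e$ for each
bridge is at most
\[
1+n^2\sum_{r\ge1}\frac{(C\log n)^r}{\lfloor(r-1)/2\rfloor!}
\le e^{C(\log n)^2}.
\]
The bridges of span less than $8$ contribute a factor at most $(1+e)^7$.
Multiplying over the intervals and the two half-plane walks, and using
(\ref{submult}), we obtain
\[
\sum_{w\in\CW_n}e^{T(w)}\le e^{C(\log n)^3}\,\#\CW_n.
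\]
So there is an integer $T_0\le C(\log n)^3$ such that at least half of the
walks in $\CW_n$ have $T(w)\le T_0$. The $\oplus$-product of the bridges of
such a walk belongs to $\CB_n$. The walk can be recovered from this product,
the sizes of the bridges, and the number of them that come from $p$. With
Corollary~\ref{C:halfplane}, this gives
\[
\#\CW_n\le2(n+1)^{T_0+1}\,\#\CB_n
\le6nA(n)^2(n+1)^{T_0+1}\,\#\CD_n
\le e^{C(\log n)^4}\,\#\CD_n.
\]
The result follows from (\ref{submult}) and (\ref{supermult}).
\end{proof}

\section{Framed walks and routes}
\label{S:frames}

Fix $n\ge2$ for the rest of the paper. All walks will have size at most $n$.
We call a quantity {\em moderate} if it is at most $\exp(C(\log n)^4)$ for an
absolute constant $C$. The numbers $n$ and $A(n)$ are moderate, as is a
product of boundedly many moderate quantities.

To work on a piece of a walk without looking at the rest, we replace the
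rest by two quadrants that contain it.

\begin{definition}
A {\em quadrant} is the image of $\{0,1,\ldots\}^2$ under an isometry of
$\Z^2$, where the isometry is regarded as part of the data. Its {\em apex}
is the image of the origin. A {\em framed walk} is a triple $(Q^-,w,Q^+)$,
up to translation, in which the quadrants $Q^\pm$ and the walk $w$ are
pairwise disjoint, the apex of $Q^-$ is adjacent to the first vertex of $w$,
and the apex of $Q^+$ is adjacent to the last. Its size is $|w|$.
\end{definition}

A walk has at most $32^2$ frames. We think of a framed walk as being
traversed in the order: the rest of $Q^-$, the apex of $Q^-$, the vertices
of $w$, the apex of $Q^+$, the rest of $Q^+$.

\begin{definition}
A {\em move} of a walk or a framed walk chooses a vertex or an apex and
applies a symmetry fixing that point either to everything after it or to
everything before it. The result is required to be a walk or a framed walk,
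respectively. A {\em route} is a finite sequence in which consecutive terms
differ by a move.
\end{definition}

\begin{definition}
Let $e_1=(1,0)$ and $e_2=(0,1)$. The {\em standard frame} of a bridge $w$ of
size $m$ is given by the isometries $z\mapsto w_1-e_2-z$ and
$z\mapsto w_m+e_2+z$. The {\em corner frame} of a corner walk is given by
$z\mapsto w_1-e_1-z$ and $z\mapsto w_m+e_2+z$.
\end{definition}

In both cases $Q^-$ is a southwest quadrant and $Q^+$ is a northeast
quadrant. The reversal of a route is a route. We use three further
observations repeatedly.

\smallskip\noindent
{\em Embedding.} Suppose that $w$ is a sub-walk of a larger walk, framed or
not. Suppose that $w$ has a frame whose apexes are the points just before
and after $w$, where these exist, and whose quadrants contain everything
before $w$ and everything after $w$, respectively. Then a route that starts
from $w$ in this frame induces a route of the larger walk, in which the
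contents of each quadrant are carried along rigidly.

\smallskip\noindent
{\em Switching.} Suppose that a step goes north or east, everything before
it is weakly southwest of its starting point, and everything after it is
weakly northeast of its end point. Then transposing everything after either
of these two points is a move. Doing both changes the step from north to
east, or from east to north, and changes nothing else. In the same way we
can transpose a diagonal walk that lies between two such steps.

\smallskip\noindent
{\em Carrying.} Suppose that a walk, framed or not, consists of parts that
occupy disjoint sets of rows and are joined by north steps. A reflection in
a vertical line that is a move for one part alone is then a move for the
whole. A second reflection, at the appropriate end of that part, restores
the orientation of whatever was carried along. The same holds with columns,
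east steps and horizontal lines.

\smallskip
The extra terms that switching and carrying add to our routes are always
within a bounded number of moves of the other terms. Since $O(n)$ moves are
available from any state, they affect multiplicities only by a moderate
factor.

\begin{definition}
A {\em model} of a walk $v$ is any of the diagonal walks $\Phi(w)$,
$\Phi(w)^\tr$, $\Phi(w)^\dagger$, $\Phi(w)^*$, where $w$ is a corner walk
congruent to $v$. A {\em $k$-splitting} of $v$ is a product
$u^1\oplus\cdots\oplus u^k$ of models of $k$ nonempty sub-walks of $v$,
taken in any order, that partition the vertices of $v$.
\end{definition}

\begin{lemma}
\label{L:routes}
There are families of routes, each of moderate multiplicity, that lead
\begin{itemize}
\item[(i)] from each corner walk $w$ in its corner frame to $\Phi(w)$ in its
standard frame;
\item[(ii)] from each bridge $B$ in its standard frame to a $1$- or
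$2$-splitting of $B$ in its standard frame;
\item[(iii)] from each corner walk $w$ with $|w|\ge2$ in its corner frame to
a $2$- or $3$-splitting of $w$ in its standard frame.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Perform $S_1$, carrying $Q^-$. Throughout, $Q^-$ is strictly to the left
of everything else and $Q^+$ is strictly above the walk. At the end,
everything after the first vertex is weakly northeast of it, and so we can
switch the incoming step to north. The three parts now occupy disjoint sets
of rows. Perform $S_2$, carrying $Q^+$. The only properties of $Q^+$ that
this uses are that it starts strictly above $w$ and weakly to the right of
$w_1$.

\noindent
(ii) Perform the transformation of Corollary~\ref{C:halfplane}, carrying the
quadrants. In the notation of its proof, we reach a diagonal walk that
consists of $p'=S_1(\bar p^\tr)^\tr$, an east step, and $q'=S_2(q)$. (If $p$
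is empty, omit $p'$.) In each of $p'$ and $q'$ the first vertex is leftmost
and the last is rightmost. Switch the two outer steps to east. The parts
$Q^-,p',q',Q^+$ then occupy disjoint sets of columns. By carrying, we can
apply the transpose of the procedure $S_2$ to $p'$ and the procedure $S_1$
to $q'$. These produce $\Phi(\bar p^\tr)^\tr$ and $\Phi(q^*)^*$, which are
models of $p$ and $q$. Finally, switch the connecting steps to north.

\noindent
(iii) Suppose first that $w_1$ is not lowest. Cut $w$ just before its first
visit to its bottom row, into a nonempty part $p$ and a bridge $B$. Reflect
$p$ in that row, carrying $Q^-$. We obtain $\bar p\oplus B$ in its corner
frame, where $\bar p$ is a corner walk. The set $B\cup Q^+$ is strictly
above $\bar p$ and weakly to the right of its first vertex. So the moves in
(i) lead to $\Phi(\bar p)\oplus B$ in its standard frame. Now embed the
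route (ii) for $B$.

Suppose next that $w_1$ is lowest, so that the first step goes north or
east. Let $w'$ be $w$ without its first vertex. Everything before $w_2$ lies
in the southwest quadrant with apex $w_1$. Transpose it about $w_2$. If the
first step went north, then $w'$ is a corner walk and this quadrant now has
apex $w_2-e_1$, and we embed the route (i) for $w'$. If the first step went
east, then $w'$ is a bridge and the quadrant now has apex $w_2-e_2$, and we
embed the route (ii) for $w'$. In either case we finish by switching to
restore the standard frame. The single vertex $w_1$ is a model of itself.

It remains to bound the multiplicities. Each route has a bounded number of
stages. A stage is either a bounded number of moves or a symmetric version
of the procedure in Corollary~\ref{C:corner} applied to one of at most three
parts. Given a term of a route, the stage to which it belongs, and the sizes
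of the parts, we can undo the stages one by one, with a moderate number of
choices for each. This recovers the initial walk and the position in the
route.
\end{proof}

\begin{proposition}
\label{P:split}
For each walk $v$ with $|v|\ge2$ and each model $u$ of $v$, there is a route
from $u$ to a $2$- or $3$-splitting of $v$, both in their standard frames.
The family of these routes, indexed by the pairs $(v,u)$, has moderate
multiplicity.
\end{proposition}

\begin{proof}
If $u=\Phi(w)$ for a corner walk $w$ congruent to $v$, follow the route in
Lemma~\ref{L:routes}(i) backwards and then the route in
Lemma~\ref{L:routes}(iii). A splitting of $w$ is also a splitting of $v$.
The operation $\dagger$ preserves routes, standard frames and splittings,
which takes care of $u=\Phi(w)^\dagger$. The other two cases reduce to these
if we begin by transposing $u$. Each $w$ is used for at most $64$ pairs
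$(v,u)$.
\end{proof}

\section{Resampling a diagonal walk}
\label{S:resample}

\begin{definition}
The {\em load} of a random route whose terms have size $m$ is
\[
\mu^m\max_s\E[\text{number of terms equal to }s].
\]
A single random state is regarded as a route with one term. A route may be
defined only on some event, and it then has no terms off that event.
\end{definition}

Loads are subadditive when routes are concatenated and when an event is
divided into cases.

\begin{definition}
Let $\Lambda(k)$ be the infimum of the loads of random routes whose two ends
are independent uniform members of $\CD_k$ in their standard frames.
\end{definition}

\begin{lemma}
\label{L:refresh}
Suppose that $\Lambda(k)<\infty$. Consider a random state of size $m$,
framed or not, that has moderate load and has the form $X\oplus D\oplus X'$.
Here the sizes of the parts are fixed, $D\in\CD_k$, and the quadrants of the
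standard frame of $D$ contain everything before $D$ and everything after
$D$, respectively. Let $\CD'$ be a subset of $\CD_k$ for which
$\mu^k/\#\CD'$ is moderate. Then there is a random route that replaces $D$
by a uniform member $D'$ of $\CD'$, independent of all earlier choices, and
whose load is at most a moderate multiple of $\Lambda(k)$. Its final state
has moderate load.
\end{lemma}

\begin{proof}
Take a random route as in the definition of $\Lambda(k)$ with load at most
$2\Lambda(k)$. Let $g(d,d';s')$ be its expected number of visits to $s'$
given that its ends are $d$ and $d'$. By (\ref{supermult}),
\[
\sum_{d,d'\in\CD_k}g(d,d';s')
\le2\Lambda(k)\mu^{-k}(\#\CD_k)^2\le2\Lambda(k)\mu^k.
\]
Choose $D'$, sample this route conditioned on having ends $D$ and $D'$, and
embed it. A term $s$ of the embedded route, together with one of at most
$32^2$ frames for its middle part, determines $X$, $X'$ and the
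corresponding term $s'$ of the inner route. Hence, if the initial state has
load $\lambda$, the expected number of visits to $s$ is at most
\[
32^2\cdot\frac{\lambda\mu^{-m}}{\#\CD'}\cdot2\Lambda(k)\mu^k.
\]
The final state has load at most $\lambda\,\#\CD_k/\#\CD'$.
\end{proof}

We call this operation {\em refreshing} $D$. Unless we say otherwise we take
$\CD'=\CD_k$, as Proposition~\ref{P:count} allows.

\begin{proposition}
\label{P:resample}
For $1\le m\le n$, $\Lambda(m)\le\exp(C(\log n)^5)$.
\end{proposition}

\begin{proof}
We have $\Lambda(1)\le\mu$. It is therefore enough to show that there is a
moderate $H$ such that
\begin{equation}
\label{recursion}
\Lambda(m)\le H\max_{k\le\lceil m/2\rceil}\Lambda(k),
\quad 2\le m\le n.
\end{equation}

Let $D$ be uniform on $\CD_m$. We build a route from $D$ in rounds. At the
start of each round the state is
\[
G\oplus u\oplus G'
\]
in its standard frame, with the following properties.
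\begin{itemize}
\item The walk $u$ is a model of a sub-walk $v$ of $D$, and $|u|>m/2$.
\item The walks $u,v$ and the sizes $|G|,|G'|$ are functions of $D$.
\item Given $D$, the possibly empty walks $G$ and $G'$ are independent
uniform diagonal walks of their sizes.
\end{itemize}
Initially $u=v=D$. In each round we first embed the route of
Proposition~\ref{P:split}, which replaces $u$ by a splitting of $v$. If one
of the new models has size greater than $m/2$, it becomes the next $u$. We
then refresh the whole of the part before it and the whole of the part after
it, to obtain the next $G$ and $G'$. These parts are diagonal and have size
less than $m/2$. If there is no such model, we stop. There are at most $m$
rounds.

We claim that the splitting portion of a round has moderate load. Fix the
number of the round and the sizes $i=|G|$ and $j=|G'|$. A term $s$, together
with a frame for its middle part, determines $G$, $G'$ and a term $s'$ of
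the inner route. By Proposition~\ref{P:split}, $s'$ occurs a moderate number
of times in the routes of all the pairs $(v,u)$. A given $v$ is a sub-walk
of at most
\[
16\sum_{i'+j'=i+j}\#\CW_{i'}\,\#\CW_{j'}
\]
members of $\CD_m$. By Proposition~\ref{P:count}, the expected number of
visits to $s$ is thus at most a moderate multiple of
\[
\frac{\mu^{i+j}}{\#\CD_m\,\#\CD_i\,\#\CD_j},
\]
and hence at most a moderate multiple of $\mu^{-m}$. This proves the claim.
The bound is obtained afresh in each round, so nothing accumulates from one
round to the next. In particular, the state reached after the splitting has
moderate load. We can therefore apply Lemma~\ref{L:refresh} to the two
refreshments, after dividing into polynomially many cases according to the
sizes of the parts.

When the rounds stop, the state has moderate load and is a product of at
most five diagonal blocks, each of size at most $m/2$. Consider the step
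that follows vertex number $\lfloor m/2\rfloor$. If it lies inside a block,
with $i$ vertices of the block before it and $j$ after it, refresh that
block using
\[
\CD'=\{d\oplus d':d\in\CD_i,\ d'\in\CD_j\}.
\]
The state is now a product of diagonal walks of sizes $\lfloor m/2\rfloor$
and $\lceil m/2\rceil$. Refresh both. The final state is independent of $D$,
and the whole route has load at most a moderate multiple of
$\max_{k\le\lceil m/2\rceil}\Lambda(k)$.

Take two copies of this route that have the same final state and are
conditionally independent given that state. Their initial states are
independent and uniform. Following one copy forwards and the other backwards
gives (\ref{recursion}).
\end{proof}

\section{The spectral gap}
\label{S:gap}

\begin{proposition}
\label{P:flow}
There is a random route of unframed walks whose ends are independent uniform
members of $\CW_n$ and whose load is at most $\exp(C(\log n)^5)$.
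\end{proposition}

\begin{proof}
Let $W$ be uniform on $\CW_n$. As at the end of the previous proof, it is
enough to find a route with such a load from $W$ to a state that is
independent of $W$. We again work in rounds. At the start of each round the
state is $I\oplus G\oplus J$, where any of the parts may be empty and the
following hold.
\begin{itemize}
\item The walks $I$ and $J$ are functions of $W$, and they are congruent to
an initial and a terminal sub-walk of $W$, respectively.
\item The walks $I^\dagger$ and $J$ are half-plane walks.
\item Given $W$, the walk $G$ is a uniform diagonal walk of its size.
\end{itemize}
We reach such a state, with $G$ empty, by reflecting in the top row of $W$
everything after the last visit to that row.

Suppose that $J$ is nonempty. Reflect in the top row of $J$ everything after
the last visit to that row. The state becomes
$I\oplus G\oplus B\oplus J'$, where $B$ is a nonempty bridge and $J'$ is a
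half-plane walk or is empty. The four parts occupy disjoint sets of rows. By
carrying, we can apply Corollary~\ref{C:halfplane} to $B$ and $J'$, and its
image under $\dagger$ to $I$. We reach
\[
\tilde I\oplus G\oplus\tilde B\oplus\tilde J',
\]
where $\tilde B$ is diagonal, $\tilde I$ is weakly southwest of its last
vertex, and $\tilde J'$ is weakly northeast of its first vertex. Refresh
$G\oplus\tilde B$ to obtain the next $G$. Then undo the reflections that
produced $\tilde I$ and $\tilde J'$, and take $J'$ as the next $J$.

When $J$ is empty we use the image of this procedure under $\dagger$ to
shorten $I$. After at most $n$ rounds both $I$ and $J$ are empty, and the
state is uniform on $\CD_n$ and independent of $W$.

Consider a term $s$ of a round that is not in the interior of the
refreshment. Fix the number of the round and the sizes of the parts, and let
$k$ be the size of the current $G$. By Corollary~\ref{C:halfplane}, $s$
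determines $G$, the position in the round, and the two end portions of $W$
of total size $n-k$, up to a moderate number of choices. These portions can
be completed to $W$ in at most $16\,\#\CW_k$ ways. So the expected number of
visits to $s$ is at most a moderate multiple of
\[
\frac{\#\CW_k}{\#\CW_n\,\#\CD_k},
\]
and hence of $\mu^{-n}$. These portions of the route therefore have moderate
load. Lemma~\ref{L:refresh} and Proposition~\ref{P:resample} bound the load
of the refreshments, and summing over the polynomially many cases completes
the proof.
\end{proof}

Write $P$ for the transition matrix of the pivot algorithm on $\CW_n$ and
$\pi$ for the uniform distribution. The {\em spectral gap} is $1-\lambda_2$,
where $\lambda_2$ is the second largest eigenvalue of $P$. We use the
inequality of Lawler and Sokal \cite{LS} and Sinclair and Jerrum \cite{SJ}:
for a finite reversible chain, $1-\lambda_2\ge h^2/2$, where
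\[
h:=\min_{0<\pi(S)\le1/2}\ \frac1{\pi(S)}
\sum_{w\in S,\ w'\notin S}\pi(w)P(w,w').
\]

\begin{theorem}
\label{T:main}
There is an absolute constant $C$ such that the following hold for the pivot
algorithm on $\Z^2$ and every $n\ge2$.
\begin{itemize}
\item[(i)] The spectral gap is at least $\exp(-C(\log n)^5)$.
\item[(ii)] If $0<\varepsilon<1$ and
$t\ge\exp(C(\log n)^5)\log(2/\varepsilon)$, then
\[
\max_{w\in\CW_n}\|P^t(w,\cdot)-\pi\|_{\mathrm{TV}}\le\varepsilon.
\]
\end{itemize}
\end{theorem}

\begin{proof}
(i) A move that acts on a terminal segment is a possible transition of $P$.
A move that applies a symmetry $\sigma$ to an initial segment can be made
with two transitions: apply $\sigma^{-1}$ to the complementary terminal
segment, and then pivot the whole walk about its first vertex. The
intermediate walk is one of the eight symmetric images of the final one. So,
at the cost of a factor $9$, we may suppose that the route in
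Proposition~\ref{P:flow} consists of transitions of $P$. Let
$\lambda\le\exp(C(\log n)^5)$ be its load.

Take $S\subset\CW_n$ with $0<\pi(S)\le1/2$, and let $\partial S$ be the set
of members of $S$ from which the chain can leave $S$ in one transition. The
route starts in $S$ and ends outside $S$ with probability at least
$\pi(S)/2$, and on that event it visits $\partial S$. Hence
\[
\pi(S)/2\le\lambda\mu^{-n}\,\#\partial S.
\]
Every possible transition has probability at least $1/(8n)$. By
Proposition~\ref{P:count},
\[
h\ge\frac{\mu^n}{16\,n\,\lambda\,\#\CW_n}\ge\exp(-C(\log n)^5),
\]
and (i) follows.

\noindent
(ii) The identity symmetry is chosen with probability $1/8$, and so every
eigenvalue of $P$ is at least $-3/4$. Since $P$ is symmetric, the total
variation distance at time $t$ is at most
$(\#\CW_n)^{1/2}\max(\lambda_2,3/4)^t$. Now use (i) and $\#\CW_n\le4^n$.
\end{proof}

\end{document}
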